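# Bounded Betti Numbers for Non-Kähler Elliptic Calabi-Yau Threefolds

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

In this paper a *Calabi-Yau threefold* is a compact connected complex manifold $X$ of dimension three whose canonical bundle carries a flat Hermitian metric. This is the convention of [23], and it includes every $X$ with $K_X$ trivial or torsion. We do not assume that $X$ is Kähler or simply connected. We call $X$ *elliptic* if it has a dominant meromorphic map to a compact complex surface whose general fibre, after resolving indeterminacy, is a smooth connected curve of genus one. The surface need not be algebraic.

In dimension two, the Betti numbers of a Calabi-Yau manifold add up to at most 24, whether or not it is Kähler. In dimension three the two cases are very different. Gross [13] showed that projective elliptic Calabi-Yau threefolds with $h^1(\mathcal O)=h^2(\mathcal O)=0$ and rational base form finitely many families up to birational equivalence. This was strengthened to boundedness in [7] and extended to other fibrations in [6]. The preprint [25] announces a bound for the Hodge numbers of all projective Calabi-Yau threefolds. Without the Kähler condition, on the other hand, $b_3$ is unbounded by the construction of Clemens and Friedman [9], and $b_2$ is unbounded by those of Fine and Panov [8] and of Hashimoto and Sano [16]. The canonical bundle can even have infinite order ([23], Example 3.1).

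This leaves the question of whether an elliptic fibration alone, with no projectivity, bounds the Betti numbers. We show that it does.

**Theorem 0.1.** *There is a positive integer $N$ such that every elliptic Calabi-Yau threefold $X$, Kähler or not, satisfies*
$$b_k(X)\le N\ \text{ for all } k,\qquad K_X^{\otimes N}\cong\mathcal O_X .$$

Some comments on the statement are in order.

First, the algebraic reduction of a threefold of algebraic dimension two is an elliptic fibration ([24], Theorem 12.4). So the theorem bounds all Betti numbers, and hence the Euler number, of Calabi-Yau threefolds of algebraic dimension two. The examples of [16] have algebraic dimension one and unbounded Euler number. As far as I know, outside the Kähler and Moishezon cases such bounds were available only for special constructions, such as the principal elliptic bundles of [11].

Secondly, the conclusion cannot be improved to finiteness of homotopy types. Example 3.6 gives simply connected elliptic threefolds with trivial canonical bundle and with unbounded torsion in $H_2$.

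Thirdly, it is not enough to assume that $c_1(X)=0$ in integral cohomology. For any compact complex surface $S$, remove the zero section from $K_S$ and divide by multiplication by 2. The result is an elliptic threefold with $c_1=0$ and $b_2\ge b_2(S)-1$. The theorem also fails in dimension four, as one sees by multiplying the examples of [9] or [16] by an elliptic curve.

We treat separately the base with its discriminant, and the twisting of the fibration, a division used in [13]. For the base we prove the following. Put
$$\mathcal D=\{\tfrac1{12},\tfrac16,\tfrac14,\tfrac13\}\cup\{1-\tfrac1m : m\ge1\}.$$

**Theorem 0.2.** *There is a constant $d$ with the following property. The base of an elliptic Calabi-Yau threefold $X$ has a normal bimeromorphic model $\bar S$ such that no divisor of $X$ is contracted to a point of $\bar S$. It carries a divisor $\Delta$ with coefficients in $\mathcal D$ such that $(\bar S,\Delta)$ is klt and $K_{\bar S}+\Delta$ is torsion. One of the following holds.*

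*(i) $\Delta=0$ and $\bar S$ has only Du Val singularities.*

*(ii) $\bar S$ is projective and has a very ample divisor $H$ with $H^2\le d$.*

*(iii) $\bar S$ is a smooth elliptic Hopf surface.*

For projective $X$, such models come from the minimal model program (Grassi [12], Gross [13]), and they are bounded using results of Alexeev [1]; compare [4] and [7]. That program is not available for our $X$, so we work with the fibration only in codimension one.

The twisting is the main difficulty. In the projective case it is measured by a Tate-Shafarevich group, which is finite for the threefolds of [13]. The analytic group, studied by Nakayama [20], can have elements of infinite order, and then there is no multisection. Instead of counting twists, we bound the $E_2$ term of a Leray spectral sequence. The obstacle is that we control the fibration only outside a finite set of points of the base, whose number is not bounded, and each point could contribute to $b_3$. We show in §3 that these points contribute nothing. The reason is that the fibre over each of them has image of dimension at most one in $X$.

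The constant $N$ is not made explicit.

## §1. Generalities on Meromorphic Elliptic Fibrations.

Cohomology has rational coefficients unless others are indicated. We call a $\mathbf Q$-line bundle on a complex manifold *flat* if some positive multiple has a Hermitian metric of zero curvature. We use three elementary facts.

- A flat bundle has degree zero on compact curves.
- A bundle which is flat outside an analytic set of codimension two is flat, since pluriharmonic functions extend across such sets.
- A non-zero effective divisor on a compact manifold is not flat, by the maximum principle.

Fix an elliptic Calabi-Yau threefold $X$ together with its fibration.

**Definition 1.1.** A *model* of the fibration is a pair of holomorphic maps $\mu:W\to X$ and $f:W\to S$ inducing it, where $\mu$ is a composition of blow-ups with smooth centres and $S$ is a smooth compact surface bimeromorphic to the base. We write $E=K_{W/X}$. This is an effective divisor whose support is the exceptional locus of $\mu$.

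By Hironaka's theorems, every smooth compact surface bimeromorphic to the base occurs in some model. The next lemma is Kodaira's theory of elliptic surfaces with a parameter.

**Lemma 1.2.** *For each $S$ there are a model, a finite set $T\subseteq S$, and a factorization*
$$W^\circ=f^{-1}(S^\circ)\xrightarrow{\ \pi\ }Y\xrightarrow{\ g\ }S^\circ=S-T$$
*with $Y$ smooth and $\pi$ a proper modification, such that:*

*1) $g$ has one-dimensional fibres. Its set of critical values is $D\cap S^\circ$, where $D\subseteq S$ is a compact curve, possibly empty, which is smooth outside $T$.*

*2) Over a small disc in $S^\circ$ transverse to $D$, the map $g$ is a relatively minimal elliptic surface, which we call a slice. Locally along $D\cap S^\circ$, each component of $g^{-1}(D)$ cuts out one reduced irreducible curve on each slice. The Kodaira type is constant along each component of $D\cap S^\circ$.*

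*3) The sheaves $R^qg_*\mathbf Q$ are locally constant on $S^\circ-D$ and on $D\cap S^\circ$.*

*4) For a curve $C\subseteq S$, let $m_C$ and $e_C$ be the multiplicity and the Euler number of the general fibre of $g$ over $C$. There is a line bundle $\lambda$ on $S^\circ$ with*
$$K_Y=g^*\Big(K_S+\lambda+\sum(1-\tfrac1{m_C})C\Big),\qquad \lambda^{\otimes12}\cong\mathcal O_{S^\circ}\Big(\sum e_CC\Big).$$

*Proof:* Start with any model, and let $D_0$ be the one-dimensional part of the set of critical values of $f$. Blow up $W$ so that $f^{-1}(D_0)$ has simple normal crossings. Put into $T$:

- the isolated critical values of $f$ and the singular points of $D_0$;
- the points which are images of strata of $f^{-1}(D_0)$, and the critical values of the remaining strata;
- the points at which one of the constructible sheaves $R^qf_*\mathbf Q$ is not locally constant along $D_0$.

Near a point of $D_0-T$, choose coordinates $(x,y)$ with $D_0=\{x=0\}$. Then $y\circ f$ is a submersion on $W$ and on every stratum. We obtain a smooth family of elliptic surfaces over the $x$-disc, and each local component of $f^{-1}(D_0)$ is a family of reduced irreducible curves.

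Arithmetic genus and self-intersection are constant in such a family. So if one member is a $(-1)$-curve, the component is a $\mathbf P^1$-bundle with normal degree $-1$, and it can be blown down smoothly [10]. Repeat until the slices are relatively minimal. By uniqueness of relatively minimal models, the contracted curves are determined by the dual graph of the fibre, with its genera and multiplicities. The local contractions therefore glue to give $\pi$.

Let $D$ be the union of the components of $D_0$ over which $g$ is not smooth. This gives 1) and 2). Since $\pi$ has degree one, $R^qg_*\mathbf Q$ is a direct summand of $R^qf_*\mathbf Q$ on $S^\circ$, which gives 3).

For 4), put $\lambda=g_*\omega_{Y/S^\circ}$. Every fibre $F$ of $g$ has $h^0(\omega_F)=1$, so $\lambda$ is a line bundle and commutes with restriction to slices. By Kodaira's local calculations ([18]; [2], V.7–12), the map $g^*\lambda\to\omega_{Y/S^\circ}$ vanishes on each slice exactly along $(1-1/m_C)g^*C$. By the same calculations, the modular discriminant is a section of $\lambda^{\otimes 12}$ vanishing to order $e_C$ along $C$. •

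The $j$-invariant is meromorphic on $S^\circ$, and hence on $S$ by Levi's theorem. Let $a_C$ be the order of its pole along $C$. Thus $a_C=a$ for the types ${}_mI_a$ and $I_a^*$, and $a_C=0$ otherwise. We set
$$\delta_C=\frac{e_C-a_C}{12}+1-\frac1{m_C}.$$
Its values are as follows.

| type | ${}_mI_a$ | $II$ | $III$ | $IV$ | $I_a^*$ | $IV^*$ | $III^*$ | $II^*$ |
|---|---|---|---|---|---|---|---|---|
| $\delta_C$ | $1-\frac1m$ | $\frac16$ | $\frac14$ | $\frac13$ | $\frac12$ | $\frac23$ | $\frac34$ | $\frac56$ |

The type of $C$ is the same in every model on which $C$ appears.

**Lemma 1.3.** *In the situation of Lemma 1.2:*

*1) No component of $E$ dominates $S$, and $\pi_*E=g^*R$ for an effective $\mathbf Q$-divisor $R$ on $S$.*

*2) The exceptional locus of $\pi$ is contained in $E$.*

*3) A curve of $S$ is a component of $R$ if and only if it is not the image of a divisor of $X$.*

*4) $K_S+\sum(\delta_C+a_C/12)C-R$ is flat.*

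*Proof:* On a general fibre of $f$, both $K_W$ and $\mu^*K_X$ have degree zero. So $E$ has degree zero there, and none of its components dominates $S$.

The bundle $K_Y-\pi_*E$ agrees with $\mu^*K_X$ outside codimension two, so it is flat. By Lemma 1.2, 4), $K_Y$ has degree zero on every component of every fibre. The same is then true of $\pi_*E$, and Zariski's lemma on the slices gives 1).

Let $E'=K_{W^\circ/Y}$, an effective divisor whose support is the exceptional locus of $\pi$. The divisor $E-E'-\pi^*\pi_*E$ on $W^\circ$ is $\pi$-exceptional and flat. The contracted curves on each slice have negative definite intersection matrix, so this divisor is zero. Hence $E\ge E'$, which is 2).

The divisors of $X$ correspond to the divisors of $W$ not contained in $E$. Thus 3) follows from 1) and 2).

The pull-back to $Y$ of the class in 4) is $K_Y-\pi_*E$. Take a local generator of a suitable multiple of this class. The logarithm of the norm of its pull-back, in the flat metric, is pluriharmonic and hence constant on the fibres of $g$. It descends to a continuous function which is pluriharmonic outside $D$, and therefore across $D$. So the class is flat on $S^\circ$, and hence on $S$. •

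## §2. Proof of Theorem 0.2 and Bounds for the Discriminant.

We use the Enriques-Kodaira classification [2] and the following results.

**(A)** ([14], Theorem 1.5.) Let $\mathcal A\subseteq[0,1]$ satisfy the descending chain condition. Among projective log canonical surface pairs $(Z,B)$ with $K_Z+B\equiv0$ and coefficients in $\mathcal A$, only finitely many coefficients occur.

**(B)** ([1], Theorem 6.9.) Fix $\epsilon>0$. Consider the projective $\epsilon$-klt surface pairs $(Z,B)$ with $-(K_Z+B)$ nef, excluding those for which $K_Z\equiv0$, $B=0$ and $Z$ has only Du Val singularities. The surfaces $Z$ form a bounded family.

**(C)** ([21], Corollary 1.11.) For projective klt surface pairs with $K_Z+B\equiv0$ and coefficients in a fixed finite set of rational numbers, a fixed multiple of $K_Z+B$ is linearly trivial.

**(D)** (Kodaira; see [23], Theorem 1.4(d).) A compact complex surface with flat canonical bundle has torsion canonical bundle. It is then minimal of Kodaira dimension zero, so $12K$ is trivial and its Betti numbers add up to at most 24.

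We first deal with bases of class VII.

**Lemma 2.1.** *Let $S$ be a surface of class VII, and let $B$ be an effective $\mathbf Q$-divisor with $(S,B)$ klt and $K_S+B$ flat. Then $S$ is an elliptic Hopf surface. In particular there is an elliptic fibration $\psi:S\to\mathbf P^1$ with fibres $\psi^*p=n_pC_p$, each $C_p$ smooth elliptic. The $C_p$ are the only curves on $S$, and*
$$K_S=\psi^*K_{\mathbf P^1}+\sum(n_p-1)C_p .$$

*Proof:* Choose $n$ such that $nB$ is integral and $n(K_S+B)$ is given by a unitary character which is trivial on the torsion of $H_1(S,\mathbf Z)$. This character has an $n$-th root. So there are a unitary flat line bundle $L$ and a meromorphic section $s$ of $(K_S\otimes L)^{\otimes n}$ with divisor $-nB$.

Let $p:Z\to S$ be a resolution of a component of the cover obtained by taking the $n$-th root of $s$. The root defines a meromorphic section $\sigma$ of $K_Z\otimes p^*L$. Since $(S,B)$ is klt, $|s|^{2/n}$ is integrable. Thus $\sigma$ is square integrable, and so it is holomorphic.

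Suppose that $S$ has algebraic dimension zero. Then so does $Z$. Since $b_1(S)=1$, the surface $S$ is not the image of a Kähler surface, and therefore $Z$ is of class VII. On its minimal model $Z_0$, the section $\sigma$ gives an effective divisor $G$ with $K_{Z_0}-G$ flat.

Every curve on $Z_0$ has non-positive self-intersection and none is a $(-1)$-curve. By adjunction, $K_{Z_0}$ has non-negative degree on every curve. Hence
$$-b_2(Z_0)=K_{Z_0}^2=K_{Z_0}\cdot G\ge0,$$
and $b_2(Z_0)=0$. By (D) we have $G\ne0$. So $Z_0$ contains a curve, and by Kodaira's theorem ([2], V.18) it is a Hopf surface.

A finite étale cover of $Z_0$ is then a primary Hopf surface. This has an effective anticanonical divisor, defined in the standard coordinates by $z_1z_2\,\partial_1\wedge\partial_2$ or by $z_2^{m+1}\partial_1\wedge\partial_2$. Adding it to the pull-back of $G$ gives a non-zero effective flat divisor, which is impossible.

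So $S$ has algebraic dimension one, and its minimal model $S_0$ is an elliptic Hopf surface. The description of the curves and the canonical bundle of $S_0$ follows from $b_1=1$, $\chi(\mathcal O)=0$ and the canonical bundle formula.

The image $B_0$ of $B$ in $S_0$ is supported on disjoint smooth curves and has coefficients less than one. Moreover $K_S+B$ is the pull-back of $K_{S_0}+B_0$. If $S\neq S_0$, the exceptional curve of the first blow-up would have negative coefficient in $B$. Hence $S=S_0$. •

*Proof of Theorem 0.2:* By Hironaka's flattening theorem [17], there is a model with base $S_1$ in which no divisor of $X$ is contracted to a point. This property persists when $S_1$ is blown up. So we may also assume that $j$ is a morphism and that $D\cup\operatorname{Supp}R$ has simple normal crossings.

Let $J$ be a general fibre of $j$, with $J=0$ if $j$ is constant. Then $J\sim\sum a_CC$. Put
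$$\Delta_1=\sum\delta_CC+\tfrac1{12}J-R .$$
This divisor has simple normal crossings support and coefficients less than one. By Lemma 1.3, $K_{S_1}+\Delta_1$ is flat.

We claim that the components of $R$ have negative definite intersection matrix. If not, the Perron-Frobenius theorem gives a non-zero effective $\mathbf R$-divisor $P$, supported on $R$, which has non-negative degree on every curve. Then $f^*P$ is non-zero, effective and $\mu$-nef. It is $\mu$-exceptional, by Lemma 1.3, 3) and the choice of $S_1$. This contradicts the negativity lemma for the projective modification $\mu$ ([19], 3.39).

By Grauert's criterion there is a contraction $\rho:S_1\to\bar S$ of $\operatorname{Supp}R$. No divisor of $X$ is contracted to a point of $\bar S$. The divisor $\Delta=\rho_*\Delta_1$ is effective, with coefficients in $\mathcal D$. Since $K_{S_1}+\Delta_1$ has degree zero on the contracted curves, $(\bar S,\Delta)$ is numerically klt. Hence it is klt, and $\bar S$ has quotient singularities ([19], 4.11 and 4.18).

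Let $S\to\bar S$ be the minimal resolution, and write $K_S+\Delta_S$ for the pull-back of $K_{\bar S}+\Delta$. Then $\Delta_S$ is effective, $(S,\Delta_S)$ is klt, and $K_S+\Delta_S$ is flat.

If $\Delta_S=0$ we are in case (i). Otherwise $S$ has Kodaira dimension $-\infty$, since a pluricanonical divisor plus a multiple of $\Delta_S$ would be non-zero, effective and flat. So $S$ is of class VII or projective. In the first case Lemma 2.1 applies. Then $S$ has no curves of negative self-intersection, so $S=\bar S$ and we are in case (iii).

If $S$ is projective then so is $\bar S$, because its singularities are rational. By (A), the coefficients of $\Delta$ lie in a fixed finite set. A standard argument (compare [4]) shows that the pairs are $\epsilon$-klt for a fixed $\epsilon$. Otherwise there would be a sequence of them with exceptional divisors whose log discrepancies $\epsilon_k$ decrease strictly to zero. Extracting these divisors crepantly would contradict (A) for the set $\mathcal D\cup\{1-\epsilon_k\}$. Now (B) puts us in case (ii).

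That $K_{\bar S}+\Delta$ is torsion is part of the next proposition. •

Let $\bar D\subseteq\bar S$ be the union of the curves of $\bar S$ over which the general fibre of $g$ is singular or multiple.

**Proposition 2.2.** *There is an absolute constant $I$, divisible by 12, such that:*

*1) $I(K_{\bar S}+\Delta)$ is linearly trivial.*

*2) For every curve $C\subseteq\bar S$, the multiplicity $m_C$ divides $I$, and $e_C\le I$.*

*3) In case (i), $\bar D$ is empty and $j$ is constant. In case (ii), $\bar D\cdot H\le I$. In case (iii), $\bar D$ has at most $I$ components and $\psi$ has at most $I$ multiple fibres.*

*Proof:* In case (i), the equality $\Delta=0$ forces $J=0$ and $\delta_C=0$ for all curves $C\subseteq\bar S$. This gives 2) and 3), and (D) gives 1).

In case (ii), the coefficients of $\Delta$ lie in a finite set by (A). This bounds the $m_C$, and (C) gives 1). Adjunction on a general member of $|H|$ gives $\Delta\cdot H=-K_{\bar S}\cdot H\le d+2$. On $\bar S$ we have
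$$\sum e_CC\ \sim\ \rho_*J+\sum(e_C-a_C)C\ \le\ 12\Delta,$$
so $\sum e_C\,(C\cdot H)\le12(d+2)$. A component of $\bar D$ with $e_C=0$ has $\delta_C\ge1/2$. Hence $\bar D\cdot H\le14(d+2)$.

In case (iii), let $d_p$ be the coefficient of $C_p$ in $\Delta$. Then
$$K_{\bar S}+\Delta=\psi^*\Big(K_{\mathbf P^1}+\sum\theta_p\,p\Big),\qquad\theta_p=1-\frac{1-d_p}{n_p}<1 .$$
Flatness forces $\sum\theta_p=2$. The non-zero $\theta_p$ are at least $1/12$, so there are at most 24 of them. They lie in a fixed set satisfying the descending chain condition and have fixed sum, so they lie in a fixed finite set. Since $\theta_p\ge\max(d_p,1-1/n_p)$, the $n_p$ are bounded and the $d_p$ lie in a finite set. This proves 1) and bounds the $m_C$.

Finally, $j=j_0\circ\psi$ for a rational function $j_0$. The divisor $J$ consists of $\deg j_0$ fibres, so $\deg j_0\le24$. Thus $j$ has at most 24 polar curves, and $a_{C_p}\le24n_p$. As $e_C\le a_C+10$, the remaining assertions follow. •

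## §3. Leray Sheaves.

Put
$$S'=\bar S-\operatorname{Sing}\bar S-\operatorname{Sing}\bar D,\qquad D'=\bar D\cap S' .$$
We call a sheaf of $\mathbf Q$-vector spaces on $S'$ *adapted* if it is locally constant on $S'-D'$ and on $D'$.

Regard $S'$ as an open subset of the minimal resolution $S$ of $\bar S$. Apply Lemma 1.2 to $S$, and restrict $\pi$ and $g$ to the part lying over $S'$. From now on $T$ denotes the resulting finite subset of $S'$, and $S^\circ=S'-T$. We have maps
$$W^\circ\xrightarrow{\ \pi\ }Y\xrightarrow{\ g\ }S^\circ\xrightarrow{\ \iota\ }S',$$
and we set
$$\mathcal R^q=\iota_*R^qg_*\mathbf Q,\qquad\mathcal H^q=R^q(\iota g)_*\mathbf Q .$$
There are natural maps $\mathcal H^q\to\mathcal R^q$, which are isomorphisms outside $T$. We have no bound on the size of $T$.

Since $\pi$ is a proper map of oriented manifolds of the same dimension, it has a Gysin map $\pi_*$. This commutes with restriction to open subsets of $Y$. Define
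$$\tau:H^k(X)\to H^k(Y),\qquad\tau(\alpha)=\pi_*(\mu^*\alpha|_{W^\circ}).$$

**Lemma 3.1.** *The map $\tau$ is injective for $k\le3$.*

*Proof:* Let $\Sigma=\mu(E)\cup\mu(f^{-1}(S-S^\circ))$. The image of $S-S^\circ$ in $\bar S$ is finite, and no divisor of $X$ is contracted to a point of $\bar S$. So $\dim\Sigma\le1$.

By Lemma 1.3, 2), the maps $\mu$ and $\pi$ identify $X-\Sigma$ with an open subset of $Y$ over which $\pi$ is an isomorphism. On this set $\tau(\alpha)$ restricts to $\alpha$. The restriction $H^k(X)\to H^k(X-\Sigma)$ is injective for $k\le3$, because $H^k_\Sigma(X)\cong H_{6-k}(\Sigma)=0$. •

The next lemma takes the place of a polarization.

**Lemma 3.2.** *Let $P\in T$, and let $B$ be a sufficiently small neighbourhood of $P$.*

*1) For every $\alpha\in H^3(X)$, the class $\tau(\alpha)$ vanishes on $g^{-1}(B-P)$.*

*2) Some class in $H^2(g^{-1}(B-P))$ has non-zero degree on the smooth fibres of $g$.*

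*Proof:* The compact analytic set $\Sigma_P=\mu(f^{-1}(P))$ has dimension at most one, so $H^3(\Sigma_P)=0$. Thus $\mu^*\alpha$ vanishes on $f^{-1}(P)$. By proper base change it vanishes on $f^{-1}(B)$ for small $B$. Applying $\pi_*$ gives 1).

For 2), choose $u_0\in H^2(\Sigma_P)$ of degree one on every irreducible curve in $\Sigma_P$. Its pull-back to $f^{-1}(P)$ extends to a class $u\in H^2(f^{-1}(B))$.

Take a small disc through $P$ whose other points lie neither in $f(E)$ nor among the critical values of $f$. The closure of the family of fibres $F_s$ over the punctured disc is flat over the disc. Its central fibre is an effective one-cycle $\Gamma$ in $f^{-1}(P)$, homologous to $F_s$ in $f^{-1}(B)$. Hence
$$\langle u,F_s\rangle=\langle u_0,\mu_*\Gamma\rangle ,$$
which is positive unless $\mu(\Gamma)$ is a finite set.

If $\mu(\Gamma)$ were finite, then for $s$ near $P$ the compact curve $\mu(F_s)\cong F_s$ would lie in a disjoint union of coordinate balls of $X$. This is impossible. So $\pi_*u$ is the required class. •

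We next show that the singular fibres have no monodromy around the points of $T$. For algebraic fibrations, related purity statements are proved in [5], §3. The argument here is topological.

**Lemma 3.3.** *The sheaves $\mathcal R^q$ are adapted. Moreover $H^2_{\{P\}}(S',\mathcal R^1)=0$ for each $P\in T$.*

*Proof:* By Lemma 1.2, 3), we need only look near a point $P\in T$. If $P\notin D'$, a punctured ball around $P$ is simply connected. So $\mathcal R^q$ is locally constant near $P$, and both assertions hold there.

Let $P\in D'$. Choose a bidisc $B$ centred at $P$, with coordinates $(x,y)$, such that $B\cap T=\{P\}$ and $D'\cap B=\{x=0\}$. Write $D^*=D'\cap B-P$. Let $M$ be the slice $y=y_0\neq0$ and let $F$ be its fibre over $x=0$. Then $M$ retracts onto $F$. Since $g$ is a torus bundle over $B-D'$, the inclusion
$$M-F\hookrightarrow g^{-1}(B-D')\tag{3.1}$$
is a homotopy equivalence.

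A germ of $R^qg_*\mathbf Q$ at a point of $D^*$ determines a class on a nearby smooth fibre which is invariant under the loop around $D'$. This loop generates $\pi_1(B-D')$, so the germ determines a section over $B-D'$. Thus sections over $B-P$ are the same as sections of the restriction to $D^*$. To prove that $\mathcal R^q$ is adapted, it suffices to show that $R^qg_*\mathbf Q|_{D^*}$ has trivial monodromy.

This is clear for $q=0$. For $q=1$, the map from $H^1(F)$ to $H^1$ of a smooth fibre is injective for every Kodaira type. So $R^1g_*\mathbf Q|_{D^*}$ embeds in the constant system with fibre $H^0(B-D',R^1g_*\mathbf Q)$.

For $q=2$, the monodromy is a permutation of the components $G_0,\dots,G_r$ of $F$ which preserves multiplicities and intersection numbers. We may assume $r\ge1$. Then the components form an affine Dynkin diagram of type $\tilde A$, $\tilde D$ or $\tilde E$. Write $F=mF_0$ with $F_0$ primitive. An automorphism of such a diagram which fixes every vertex of multiplicity one in $F_0$ is the identity. So suppose that the monodromy takes such a component $G_i$ to $G_k$, with $k\neq i$.

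Then $G_i$ and $G_k$ lie on the same irreducible divisor of $g^{-1}(B-P)$. Small positive loops around them are therefore homologous in $g^{-1}(B-D')$, and by (3.1) also in $M-F$. Consider the exact sequence
$$H_2(M,\mathbf Z)\to H_2(M,M-F;\mathbf Z)\to H_1(M-F,\mathbf Z).$$
The first group is free on the $G_l$, the second is free on discs normal to the $G_l$, and the first map is given by the intersection matrix. So there is an integral combination $G$ of the $G_l$ with
$$G\cdot G_i=1,\qquad G\cdot G_k=-1,\qquad G\cdot G_l=0\ \text{ for } l\ne i,k .$$
Subtracting a multiple of $F_0$, we may assume that $G_k$ does not occur in $G$.

For the negative of the intersection form, the $G_l$ with $l\ne k$ are the simple roots of an irreducible root system with highest root $F_0-G_k$. The element $-G$ of the root lattice is the fundamental weight attached to $G_i$. Since $G_i$ has coefficient one in the highest root, this weight is minuscule. But minuscule weights represent the non-zero classes modulo the root lattice ([3], VI, §2.3). This contradiction shows that the monodromy is trivial.

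Finally, being adapted, $\mathcal R^1|_B$ is the pull-back of a sheaf $\mathcal G$ on the $x$-disc. By the Künneth formula, $H^2_{\{P\}}(B,\mathcal R^1)\cong H^0_{\{0\}}(\mathcal G)$. This is zero by the injectivity used above for $q=1$. •

**Lemma 3.4.** *The map $\mathcal H^2\to\mathcal R^2$ is surjective.*

*Proof:* Let $P\in T$. By Lemma 3.3, $\mathcal R^2_P=H^2(F)$, where $F$ is a nearby fibre of $g$, taken over $D'$ if $P\in D'$. We must show that $H^2(g^{-1}(B-P))\to H^2(F)$ is onto.

If $P\notin D'$, this is Lemma 3.2, 2). If $P\in D'$, then by the proof of Lemma 3.3 each component $G_i$ of $F$ is cut out on the slice by a closed divisor of $g^{-1}(B-P)$. The class of this divisor restricts to the functional $G\mapsto G_i\cdot G$ on $H_2(F)$. By Zariski's lemma, these functionals span the hyperplane of classes of degree zero on the cycle $F$. The class of Lemma 3.2, 2) lies outside this hyperplane. •

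**Theorem 3.5.** *For $k\le3$,*
$$b_k(X)\le\sum_{q=0}^{2}\dim H^{k-q}(S',\mathcal R^q).$$

*Proof:* By Lemma 3.1 it suffices to bound the dimension of the image of $\tau$.

For $k\le2$, use the Leray spectral sequence of $g$. We have $H^i(S^\circ)=H^i(S')$ for $i\le2$, and $H^0(S^\circ,R^qg_*\mathbf Q)=H^0(S',\mathcal R^q)$. The map $H^1(S',\mathcal R^1)\to H^1(S^\circ,R^1g_*\mathbf Q)$ is onto by the last assertion of Lemma 3.3. So $b_k(Y)$ itself satisfies the bound.

For $k=3$, use the Leray spectral sequence of $\iota g$. The sheaf $\mathcal H^3$ is supported on $T$. By Lemma 3.2, 1), the image of $\tau$ lies in the kernel of $H^3(Y)\to H^0(S',\mathcal H^3)$. Hence
$$b_3(X)\le\dim H^3(S',\mathcal H^0)+\dim H^2(S',\mathcal H^1)+\dim H^1(S',\mathcal H^2).$$
The kernel and cokernel of $\mathcal H^q\to\mathcal R^q$ have finite support, so they have no higher cohomology. This map therefore induces an isomorphism on $H^i$ for $i\ge2$, and also on $H^1$ when it is surjective. Lemma 3.4 now finishes the proof. •

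The right hand side does not detect the torsion produced by twisting, as the following example shows.

*Example 3.6.* We twist Schoen's threefold [22] along a $(-2)$-curve of the base. Algebraic logarithmic transformations along such curves appear in [13], Example 3.4. Ours have infinite order and create no multiple fibres.

Let $\psi_i:Z_i\to\mathbf P^1$, $i=1,2$, be rational elliptic surfaces with sections and with no common critical value. Assume that $\psi_1^{-1}(0)$ is reducible, and let $C$ be a component of it missing the zero section. The threefold $X_0=Z_1\times_{\mathbf P^1}Z_2$ is smooth, has trivial canonical bundle, and is elliptic over $Z_1$.

Over a small disc $U$ around $0$, write $Z_2=(U\times\mathbf C^*)/q^{\mathbf Z}$, with $q$ holomorphic on $U$ and $0<|q|<1$. Put $V=\psi_1^{-1}(U)$. For $n\ge1$, let $L^\times$ be the complement of the zero section in $L=\mathcal O_V(nC)$. The section of $L$ with divisor $nC$ identifies $L^\times/q^{\mathbf Z}$ with $X_0$ over $V-C$. Gluing $L^\times/q^{\mathbf Z}$ to the part of $X_0$ over $Z_1-C$, we obtain a compact elliptic threefold $X_n\to Z_1$.

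Over $V$, the holomorphic volume form of $X_0$ is $\omega\wedge dw/w$, where $\omega$ is a two-form on $V$ and $w$ is the coordinate on $\mathbf C^*$. It is unchanged when $w$ is multiplied by a unit from the base. So $K_{X_n}$ is trivial.

The fibration has local sections everywhere and $Z_1$ is simply connected. Hence $\pi_1(X_n)$ is generated by the loops in a smooth fibre $F$. We can take $F$ inside the preimage of the zero section of $Z_1$, which is a copy of $Z_2$. Thus $X_n$ is simply connected.

The preimage of $C$ is a Hopf surface diffeomorphic to $S^1\times L(2n,1)$, whose second integral homology group is $\mathbf Z/2n$. So $2n[F]=0$ in $H_2(X_n,\mathbf Z)$, and $X_n$ is not Kähler.

Let $V_0$ be a tubular neighbourhood of $C$, and take $F$ over a point outside $V_0$. The zero section of $X_0\to Z_1$ over $Z_1-V_0$ is a 4-chain in $X_n$ meeting $F$ once. When the preimage of $V_0$ is retracted onto the Hopf surface, the boundary of this chain becomes the $n$-fold covering $L(2,1)\to L(2n,1)$. So the chain can be closed up over $V_0$ to a cycle modulo $n$ which meets $F$ once.

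It follows that the order of $[F]$ is $n$ or $2n$. The threefolds $X_n$ therefore have infinitely many homotopy types.

## §4. Proof of the Main Theorem.

It remains to bound the right hand side of Theorem 3.5.

**Lemma 4.1.** *There is an absolute constant $c$ with the following property. Let $\mathcal F$ be an adapted sheaf on $S'$ with stalks of dimension at most $r$. In case (i) of Theorem 0.2, where $\mathcal F$ is a local system, assume that its monodromy group has order at most six. Then*
$$\sum_i\dim H^i(S',\mathcal F)\le cr .$$

*Proof:* In case (i), $\bar S$ has at most 22 singular points, by (D). The Galois cover $S''\to S'$ defined by the monodromy extends to a finite normal cover of $\bar S$ which is étale in codimension one. This cover again has Du Val singularities and torsion canonical class. So its minimal resolution has total Betti number at most 24.

The surface $S''$ is obtained from that resolution by removing a Du Val configuration of at most 22 rational curves and at most $6\cdot22$ points. Its Betti numbers are therefore bounded. The sheaf $\mathcal F$ is a direct summand of $r$ copies of the direct image of $\mathbf Q_{S''}$, which gives the bound.

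In case (ii), $\bar S$ and $\bar D$ are subvarieties of bounded degree in a projective space of bounded dimension, by Proposition 2.2. By Hardt's triviality theorem [15], $\bar S$ has a triangulation with a bounded number of simplices in which $\bar D$ and $\bar S-S'$ are subcomplexes.

Cover $S'$ by the open stars of the open simplices contained in it. A non-empty intersection of such stars is again such a star. Since $\mathcal F$ is constant on each open simplex, its cohomology on a star is a single stalk, placed in degree zero. So the Čech complex of this cover computes $H^*(S',\mathcal F)$, and its dimension is at most a bounded multiple of $r$.

In case (iii) we have $S'=\bar S$. By Proposition 2.2, the sheaves $R^q\psi_*\mathcal F$ on $\mathbf P^1$ are locally constant outside at most $2I$ points. Their stalks are cohomology groups of local systems of rank at most $r$ on real two-dimensional tori, so they have dimension at most $2r$. Apply the argument of case (ii) to $\mathbf P^1$, and then use the Leray spectral sequence of $\psi$. •

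*Proof of Theorem 0.1:* Choose $\bar S$ as in Theorem 0.2. By Lemma 3.3 the sheaves $\mathcal R^0$, $\mathcal R^1$ and $\mathcal R^2$ are adapted. A Kodaira fibre with Euler number $e$ has at most $\max(1,e)$ components. So by Proposition 2.2 their stalks have dimension at most $I$.

In case (i), the sheaves $\mathcal R^0$ and $\mathcal R^2$ are constant. Since $j$ is constant, the monodromy of $\mathcal R^1$ lies in the group of automorphisms of an elliptic curve fixing the origin, which has order at most six.

Lemma 4.1 therefore applies in every case, and Theorem 3.5 gives
$$b_k(X)\le3cI\qquad\text{for }k\le3 .$$
Poincaré duality gives the same bound for $k>3$.

For the canonical bundle, Lemma 1.2, 4) and the relation $J\sim\sum a_CC$ show that
$$K_Y^{\otimes I}\cong g^*\mathcal O_{S^\circ}\big(I(K_{\bar S}+\Delta)\big).$$
This is trivial by Proposition 2.2. By the proof of Lemma 3.1, $X-\Sigma$ is an open subset of $Y$, where $\Sigma$ has codimension at least two in $X$. So $K_X^{\otimes I}$ is trivial on $X-\Sigma$, and hence on $X$. We may take for $N$ any multiple of $I$ which is at least $3cI$. •

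## Bibliography

[1] Alexeev, V., "Boundedness and $K^2$ for Log Surfaces," *Internat. J. Math.* **5**, 779–810 (1994).

[2] Barth, W., Hulek, K., Peters, C., and Van de Ven, A., *Compact Complex Surfaces*, second edition, Springer, 2004.

[3] Bourbaki, N., *Groupes et Algèbres de Lie*, Chapitres IV–VI, Hermann, 1968.

[4] Di Cerbo, G., and Svaldi, R., "Birational Boundedness of Low-Dimensional Elliptic Calabi-Yau Varieties with a Section," *Compos. Math.* **157**, 1766–1806 (2021).

[5] Dolgachev, I., and Gross, M., "Elliptic Threefolds I: Ogg-Shafarevich Theory," *J. Algebraic Geom.* **3**, 39–80 (1994).

[6] Engel, P., Filipazzi, S., Greer, F., Mauri, M., and Svaldi, R., "Boundedness of Some Fibered $K$-Trivial Varieties," arXiv:2507.00973.

[7] Filipazzi, S., Hacon, C., and Svaldi, R., "Boundedness of Elliptic Calabi-Yau Threefolds," arXiv:2112.01352.

[8] Fine, J., and Panov, D., "Hyperbolic Geometry and Non-Kähler Manifolds with Trivial Canonical Bundle," *Geom. Topol.* **14**, 1723–1763 (2010).

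[9] Friedman, R., "On Threefolds with Trivial Canonical Bundle," *Proc. Sympos. Pure Math.* **53**, 103–134 (1991).

[10] Fujiki, A., and Nakano, S., "Supplement to 'On the Inverse of Monoidal Transformation'," *Publ. RIMS* **7**, 637–644 (1972).

[11] Goldstein, E., and Prokushkin, S., "Geometric Model for Complex Non-Kähler Manifolds with $SU(3)$ Structure," *Comm. Math. Phys.* **251**, 65–78 (2004).

[12] Grassi, A., "On Minimal Models of Elliptic Threefolds," *Math. Ann.* **290**, 287–301 (1991).

[13] Gross, M., "A Finiteness Theorem for Elliptic Calabi-Yau Threefolds," *Duke Math. J.* **74**, 271–299 (1994).

[14] Hacon, C., McKernan, J., and Xu, C., "ACC for Log Canonical Thresholds," *Ann. of Math.* **180**, 523–571 (2014).

[15] Hardt, R., "Semi-Algebraic Local-Triviality in Semi-Algebraic Mappings," *Amer. J. Math.* **102**, 291–302 (1980).

[16] Hashimoto, K., and Sano, T., "Examples of Non-Kähler Calabi-Yau 3-Folds with Arbitrarily Large $b_2$," arXiv:1902.01027.

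[17] Hironaka, H., "Flattening Theorem in Complex-Analytic Geometry," *Amer. J. Math.* **97**, 503–547 (1975).

[18] Kodaira, K., "On Compact Analytic Surfaces II, III," *Ann. of Math.* **77**, 563–626, and **78**, 1–40 (1963).

[19] Kollár, J., and Mori, S., *Birational Geometry of Algebraic Varieties*, Cambridge Univ. Press, 1998.

[20] Nakayama, N., "Global Structure of an Elliptic Fibration," *Publ. RIMS* **38**, 451–649 (2002).

[21] Prokhorov, Yu., and Shokurov, V., "Towards the Second Main Theorem on Complements," *J. Algebraic Geom.* **18**, 151–199 (2009).

[22] Schoen, C., "On Fiber Products of Rational Elliptic Surfaces with Section," *Math. Z.* **197**, 177–199 (1988).

[23] Tosatti, V., "Non-Kähler Calabi-Yau Manifolds," *Contemp. Math.* **644**, 261–277 (2015).

[24] Ueno, K., *Classification Theory of Algebraic Varieties and Compact Complex Spaces*, Lecture Notes in Math. 439, Springer, 1975.

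[25] Xu, K., "Picard Ranks and Hodge Numbers of Calabi-Yau Varieties," arXiv:2611.30618.
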